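\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,hyperref}
\usepackage[matrix,arrow]{xy}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\Oh}{\hat{\mathscr{O}}}
\newcommand{\Osm}{\mathscr{O}^{sm}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\FL}{\mathcal{FL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}
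\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Coh}{\mathbf{Coh}}
\newcommand{\Hig}{\mathbf{Hig}}
\newcommand{\Hec}{\mathbf{Hec}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\nn}{\mathfrak{n}^0}
\newcommand{\VBh}{\widehat{VB}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Higgs sheaves on $\mathbb{P}^1$ and Hecke-equivariant sheaves]{Higgs sheaves on $\mathbb{P}^1$ and Hecke-equivariant sheaves on modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pilloni's functor $VB$ turns equivariant sheaves on an open subset of $\mathbb{P}^1$ into sheaves on modular curves. We extend it to Higgs sheaves and prove that it becomes an equivalence onto the category of all coherent sheaves that are equivariant for the Hecke action away from $p$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

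\section{Introduction}

The starting point of this note is the main theorem of \cite{Pil}, where Pilloni, building on work of Pan \cite{Pan}, constructs automorphic sheaves from equivariant sheaves on the Hodge--Tate period domain. We prove a converse, which upgrades that theorem to an equivalence of categories.

Fix any prime $p$. Put $C=\mathbb{C}_p$, $\mathfrak g=\mathfrak{gl}_2$ and $\FL=\mathbb{P}^1_C$. For $K^1\subset \SL_2(\QQ_p)$ compact open and $N\geq 3$ prime to $p$, let $X(K^1,N)$ be the connected compactified modular curve over $C$ with level $K^1$ at $p$ and full level $N$. Its limit $X(N)$ over $K^1$ is perfectoid \cite{Sch15}, and there are maps
\[
\xymatrix@R=1.2em{ & X(N)\ar[ld]\ar[rd]^{\pi_{HT}} & \\ X(K^1,N) & & \FL. }
\]
Let $\Oh=\mathrm{colim}_N\,(\pi_{HT})_\star\OO_{X(N)}$. The exponent $sm$ denotes sections locally fixed by an open subgroup of $\SL_2(\QQ_p)$. For $U\subset\FL$ open, $\Coh_{\mathfrak g}(U)$ is the category of $\mathfrak g$-equivariant coherent sheaves. The exponent $\nn$ singles out the objects killed by the universal nilpotent subalgebra $\nn\subset\OO_{\FL}\otimes\mathfrak{sl}_2$. Set $VB(\FF)=(\FF\otimes\Oh)^{sm}$. On the connected tower, Pilloni's result reads as follows.

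\begin{thm}[{\cite[Thm.~1.1, 3.3 and 3.6]{Pil}}]\label{thm-pil}
Let $\FF\in\Coh_{\mathfrak g}(U)$. Then $VB(\FF)$ is a locally free $\Osm$-module, which comes from a finite level if $U$ is quasi-compact, and $\mathrm R^iVB(\FF)=VB(\HH^i(\nn,\FF))$. If $\nn$ kills $\FF$, then $VB(\FF)\otimes_{\Osm}\Oh=\FF\otimes\Oh$.
\end{thm}

This theory has since been extended to other Shimura varieties and to sheaves of infinite rank \cite{RC1,RC2,BCGP,Jia}. To our knowledge, the sheaves that it produces have not been characterized, even for modular curves.

The sheaves $VB(\FF)$ carry an action of the Hecke correspondences away from $p$. We call \emph{Hecke sheaf} on $U$ any coherent sheaf with such an action on the part of the modular tower lying over $U$, at some finite level at $p$. Hecke sheaves form a category $\Hec(\Osm|_U)$. There is also a category $\Hec(\Oh|_U)$ of \emph{completed} Hecke sheaves, which live at infinite level (Definition \ref{def-hecke}).

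Two constructions lead outside the image of $VB$. One can twist by a discontinuous character of the determinant, which takes its values in
\[
Q=\QQ_{>0}\cap\ZZ_p^\times .
\]
One can also form the de Rham homology of the universal elliptic curve. Accordingly, let $\Hig(U)$ be the category of triples $(\FF,\phi,\tau)$, where $\FF$ is an $\mathfrak{sl}_2$-equivariant coherent sheaf, $\phi:\FF\to\FF\otimes\Omega^1_U$ is an equivariant Higgs field, and $\tau$ is a germ of an action of an open subgroup of $Q$ on $(\FF,\phi)$. The category $\Coh_{\mathfrak g}(U)$ is the full subcategory where $\phi=0$ and $\tau$ is continuous.

Let $\BB$ be the $\Oh$-algebra of polynomial functions on the space of splittings of the Hodge filtration. It has a derivation $\partial:\BB\to\BB\otimes\Omega^1_{\FL}$. With $H=\SL_2(\Af^p)$, we put
\[
\VBh(\FF,\phi,\tau)=(\FF\otimes\BB)^{\phi+\partial=0},\qquad VB=\VBh{}^{\,sm},\qquad \DD(\EE)=(\EE\otimes\BB)^{H}.
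\]
On $\Coh_{\mathfrak g}(U)$ this $VB$ is Pilloni's functor.

\begin{thm}\label{thm-main}
Let $U\subset\FL$ be any quasi-compact open subset.
\begin{enumerate}
\item For every Hecke sheaf $\EE$ on $U$, completed or not, $\DD(\EE)$ is a vector bundle on $U$ and is naturally an object of $\Hig(U)$. The map $\DD(\EE)\otimes_{\OO_U}\BB\to\EE\otimes\BB$ is an isomorphism.
\item The functor $\VBh:\Hig(U)\to\Hec(\Oh|_U)$ is an equivalence, with quasi-inverse $\DD$.
\item The functor $VB:\Hig(U)^{\nn}\to\Hec(\Osm|_U)$ is an equivalence, with quasi-inverse $\DD$.
\end{enumerate}
\end{thm}

\begin{rem}
No integrality or $p$-adic continuity is imposed on the Hecke action, and $U$ may meet $\mathbb P^1(\QQ_p)$. An arbitrary open subset is handled by passing to the limit over its quasi-compact open subsets.
\end{rem}

\begin{coro}\label{cor-main}
The functor $VB:\Coh_{\mathfrak g}(U)^{\nn}\to\Hec(\Osm|_U)$ is fully faithful, its essential image is stable under subquotients, and
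\[
\FF=(VB(\FF)\otimes_{\Osm}\Oh)^H .
\]
Every object of $\Hec(\Osm|_U)$ is a successive extension of sheaves $VB(\FF)\otimes(\chi\circ\det)$, with $\FF\in\Coh_{\mathfrak g}(U)^{\nn}$ and $\chi:Q\to C^\times$.
\end{coro}

\begin{ex}[\ref{subsec-ex}]\label{ex1}
Near a rational point of $\FL$, every invertible Hecke sheaf is a twist of a sheaf $\omega^{\kappa}$ of overconvergent modular forms. These sheaves are thus characterized by their Hecke equivariance alone.
\end{ex}

\begin{ex}[\ref{subsec-ex}]\label{ex2}
For $U=\FL$, Hecke sheaves correspond to algebraic representations of the Borel subgroup of $\SL_2$ with a commuting germ $\tau$. Up to twisting, they are the classical automorphic vector bundles.
\end{ex}

Let us describe the proof. The main point is that a Hecke sheaf has a basis of $H$-invariant sections on every fibre of $\pi_{HT}$. On supersingular fibres this is a superrigidity theorem for semilinear representations of a rational quaternion group, which we deduce from results of Monod and Margulis (Section \ref{sec-ss}). On ordinary fibres we find invariant sections formally at a cusp, and show that their coordinates are $p$-adic modular functions (Section \ref{sec-ord}). For this we transport the continuity of the Hecke action from the supersingular locus by the maximum principle. Studying Hecke operators by restriction to the supersingular locus is an idea of Serre \cite{Ser}, developed $p$-adically by Howe \cite{How}. Finally we descend along $\pi_{HT}$ and apply on $\FL$ the nilpotent $p$-adic Simpson correspondence, in the manner of Faltings and Liu--Zhu \cite{Fal,LZ} (Section \ref{sec-proof}).

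Equivariant bundles on the Lubin--Tate and Drinfeld spaces are compared in \cite{Koh,DRC,Tay}. There the action of the local quaternion group is part of the data, whereas here it has to be constructed. Our treatment of the ordinary locus relies on $q$-expansions, and we prove nothing about other Shimura varieties.

\section{Higgs sheaves and Hecke sheaves}

\subsection{Notation}
The group $\tilde G=\{g\in\GL_2(\Af):\det g\in\QQ_{>0}\}$ acts on the connected tower, and rational scalars act trivially. For $K\subset\GL_2(\QQ_p)$ compact open, put $K^1=K\cap\SL_2(\QQ_p)$ and $G_K=\{g\in\tilde G:g_p\in K\}$. Let $H(N)\subset\SL_2(\hat\ZZ^p)$ be the principal congruence subgroup. We trivialize all Tate twists.

Write $c$ for the cusp $i\infty$, and $\infty=\pi_{HT}(c)$. Put $\delta(a)=\mat a001$ and $n(u)=\mat 1u01$. For $a\in\QQ_{>0}$ and $u\in\Af$ these elements fix $c$. They act on $q$-expansions by $q^r\mapsto q^{r/a}$ and $q^r\mapsto\psi(ru)q^r$, where $\psi$ is a character of $\Af$ with kernel $\hat\ZZ$.

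A quasi-compact open $U\subset \FL$ stable under $K^1$ defines an open $U(K^1,N)$ of $X(K^1,N)$. If $U\neq\FL$ it is affinoid, being a proper quasi-compact open subset of a connected proper curve. By \cite{Sch15}, the affinoids of $\FL$ with affinoid perfectoid preimage in all $X(N)$ form a basis; we call them \emph{standard}. The map $\pi_{HT}$ is quasi-compact and surjective, hence a $v$-cover. For a perfectoid space $S\to\FL$ we write $X(N)_S$ for the fibre product.

\subsection{Higgs sheaves}
By \cite[\S2.2]{Pil}, an $\mathfrak{sl}_2$-equivariant coherent sheaf on a quasi-compact $U$ is locally free, and the action integrates to a small $K^1$. Kernels and images of morphisms are therefore subbundles, and endomorphism algebras have finite dimension. For $i\neq0$,
\begin{equation}\label{eq-noinv}
\HH^0(U,(\Omega^1_U)^{\otimes i})^{\mathfrak{sl}_2}=0,
\end{equation}
as one sees by applying $\partial_z$ and $z\partial_z$. Applied to characteristic polynomials, this shows that equivariant Higgs fields are nilpotent.

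For $K=(1+p^m\ZZ_p)K^1$ with $m\ge2$, we have $G_K/H=K^1\times Q'$ via $g\mapsto(g_p/\sqrt{\det g},\det g)$, where $Q'$ is open in $Q$. So an object of $\Hig(U)$ carries an action of $G_K$, trivial on $H$, for small $K$. If $\FF\in\Coh_{\mathfrak g}(U)$, we let $\tau(a)$ be the action of the scalar matrix $\sqrt a$. This identifies actions of the centre of $\mathfrak g$ with continuous germs $\tau$.

\subsection{Hecke sheaves}

\begin{defi}\label{def-hecke}
Let $U$ be quasi-compact and stable under $K$. A Hecke sheaf of level $K$ is a coherent sheaf on some $U(K^1,N)$, with a semilinear action of $G_K/K^1$ on its pullback to the tower $(U(K^1,N'))_{N'}$ that extends the tautological action of $H(N)$.

A completed Hecke sheaf is a vector bundle on $\pi_{HT}^{-1}(U)\subset X(N)$, with a semilinear action of $G_K$ on its pullback to the tame tower that is tautological on $H(N)$ and continuous on $K^1$.

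The categories $\Hec(\Osm|_U)$ and $\Hec(\Oh|_U)$ are obtained by passing to the colimit over $K$ and $N$.
\end{defi}

The tame towers are ringed by the uncompleted colimits of the structure sheaves. We use the same letter for a Hecke sheaf and for the $\Osm$- or $\Oh$-module that it defines on $U$.

The group $\GL_2(\Af^p)$ acts transitively on the connected components of the usual tower $\lim_{K^p}X_{KK^p}$, with stabilizer $G_K/K^1$. By induction, Hecke sheaves of level $K$ are thus the same as $\GL_2(\Af^p)$-equivariant coherent sheaves, in the usual sense, on the part of that tower over $U$.

\begin{lem}\label{lem-free}
A $G_K$-stable coherent ideal is locally $0$ or $\OO$. Hence Hecke sheaves are locally free, and their $G_K$-invariant meromorphic sections have no poles.
\end{lem}

\begin{proof}
The isolated zeros of the ideal form an $H$-stable set with finite image at level $N$. The orbit of a non-cuspidal point has infinite image, so these zeros are cusps. A cusp is fixed by a conjugate of some $\delta(a)$, $a\neq1$, lying in $G_K$. This element divides the order of vanishing by $a$, so that order is $0$. Apply this to Fitting ideals and to ideals of denominators.
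\end{proof}

\subsection{The functor $VB$}
Let $E$ be the universal semi-abelian curve. The splittings of the canonically extended Hodge sequence
\[
0\to\omega_{E^t}\to\HH_1^{dR}(E)\to\mathrm{Lie}\,E\to0
\]
form a torsor $\mathcal P$ under $\mathrm{Hom}(\mathrm{Lie}\,E,\omega_{E^t})\simeq\Omega^1_X(\log)$. The Hodge--Tate sequence identifies the pullback of this line bundle to $X(N)$ with $\pi_{HT}^\star\mathcal T_{\FL}$, equivariantly for $\tilde G$.

Let $\mathcal N_k$ be the sheaf of functions of degree $\le k$ on $\mathcal P$. Put $\BB_k=\mathcal N_k\otimes\Oh$ and $\BB=\bigcup_k\BB_k$, and let $\partial$ be the differential along the fibres of $\mathcal P$. Then $\BB_k=\mathrm{Sym}^k\BB_1$, and there is an exact sequence
\begin{equation}\label{eq-B1}
0\to\Oh\to\BB_1\xrightarrow{\partial}\Omega^1_{\FL}\otimes\Oh\to0 .
\end{equation}

\begin{lem}\label{lem-VB}
Let $\FF\in\Hig(U)$. Then $\VBh(\FF)$ is a completed Hecke sheaf and $\VBh(\FF)\otimes\BB=\FF\otimes\BB$. Locally on $U$, there is an isomorphism $\VBh(\FF)\simeq\FF\otimes\Oh$ that is equivariant for a small $K^1$. If $\nn$ kills $\FF$, then $VB(\FF)$ is a Hecke sheaf and $VB(\FF)\otimes\Oh=\VBh(\FF)$.
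\end{lem}

\begin{proof}
Over a standard $V\subset U$, choose a section of $\mathcal P$ on the affinoid $V(K^1,N)$. Subtracting it from the universal splitting gives a $K^1$-invariant element $\xi\in\mathcal T_{\FL}\otimes\BB_1$ with $\partial\xi=\mathrm{id}$. Since $\phi$ is nilpotent, $\VBh(\FF)=\exp(-\phi(\xi))(\FF\otimes\Oh)$. This proves the first assertions.

Suppose that $\nn$ kills $\FF$. By Theorem \ref{thm-pil}, $\VBh(\FF)$ is $K^1$-equivariantly the pullback of a vector bundle on $U(K^1,N)$, for $K^1$ small. At every tame level this bundle is recovered by taking $K^1$-invariants, so it inherits the action of $G_K$.
\end{proof}

The next two sections prove the following statement.

\begin{thm}\label{thm-fibre}
Let $\EE\in\Hec(\Osm|_U)$ and $x\in U(C')$, with $C'/C$ complete and algebraically closed. The pullback of $\EE$ to $X(N)_x$ has a basis of $H$-invariant sections.
\end{thm}

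\section{Supersingular fibres}\label{sec-ss}

Let $D$ be the quaternion algebra over $\QQ$ ramified at $p$ and $\infty$. Put $\Lambda^+=D^\times\cap\mathcal O_{D_p}^\times$. Let $\Lambda\subset D^\times$ and $J\subset D_p^\times$ be the subgroups of reduced norm $1$. We give $\Lambda$ the topology of the compact group $J$, in which it is dense.

\subsection{Semilinear superrigidity}
We write $\|\cdot\|$ for the operator norm of a bounded $C$-linear map.

\begin{thm}\label{thm-super}
Let $L/C$ be a complete valued field. Let an open subgroup $\Lambda'\subset\Lambda$ act on $L$ by isometric $C$-automorphisms, with $\|\lambda-1\|_L\to0$ as $\lambda\to1$. Let $P$ be a finite-dimensional normed $L$-vector space with any semilinear action of $\Lambda'$. Then $\|\lambda-1\|_P\to0$ as $\lambda\to1$.
\end{thm}

We shrink $\Lambda'$ so that $\|\lambda-1\|_L<1$ for all $\lambda\in\Lambda'$. For a finite set $S$ of primes different from $p$, let $\Lambda_S\subset\Lambda'$ consist of the elements lying in $\SL_2(\ZZ_\ell)$ for all $\ell\notin S\cup\{p\}$. It is a finitely generated cocompact lattice in $G_S=\prod_{\ell\in S}\SL_2(\QQ_\ell)$. By strong approximation, it is dense in every proper subproduct. We use three known results.
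\begin{enumerate}
\item[(a)] If $|S|\geq2$, every finite-dimensional representation of $\Lambda_S$ over a field of characteristic $p$ has finite image \cite[Ch.~VIII]{Mar91}. In particular $\mathrm{Hom}(\Lambda_S,\mathbb R)=0$.
\item[(b)] Every non-central normal subgroup of $\Lambda$ is open \cite{Mar80}.
\item[(c)] Let $\Lambda_S$ act isometrically on a complete CAT(0) space $\mathcal B$. The action is \emph{evanescent} if there is an unbounded subset of $\mathcal B$ on which each element has bounded displacement. Suppose that it is not. Then the induced $G_S$-space, formed by the square-integrable maps $f:G_S\to\mathcal B$ with $f(g\lambda^{-1})=\lambda f(g)$, is not evanescent either. It therefore contains a non-empty stable convex subset that splits equivariantly and isometrically as $\prod_{\ell\in S}Z_\ell$, where $Z_\ell$ is an $\SL_2(\QQ_\ell)$-space (\cite{Mon}; see Thm.~9 and the summary in \S2.1 there).
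\end{enumerate}

We may replace $L$ by an ultrapower, that is, by bounded sequences modulo those tending to $0$ along a free ultrafilter. This preserves the hypotheses and makes $L$ spherically complete with value group $\mathbb R_{>0}$. Every norm on $P$ then has an orthonormal basis. Put $n=\dim P$.

\begin{lem}\label{lem-bounded}
If $|S|\geq n+1$, there is a subset $S'\subset S$ with $|S\setminus S'|\leq n-1$ such that $\Lambda_{S'}$ preserves a norm on $P$.
\end{lem}

\begin{proof}
We argue by induction on $n$, for all $L$ at once. It suffices to find a bounded orbit of norms, since its supremum is invariant. The norms inducing a given norm on $\det P$ form a complete Euclidean building $\mathcal B$ of dimension $n-1$ \cite{Par}. It is stable under $\Lambda_S$ by (a). This settles $n=1$.

Suppose that the action is evanescent. Rescaling an unbounded sequence with bounded displacements gives norms $\nu_i$ with $\max\nu_i/\nu_0=1$ and $\min\nu_i/\nu_0\to0$. Their ultralimit is a non-zero seminorm on the ultrapower of $P$, whose kernel $P'$ is non-zero and stable. Apply the induction hypothesis to $P'$ and to the quotient, and let $S'$ be the intersection of the two subsets obtained. Choose a linear splitting and multiply the invariant norm on $P'$ by a small constant. A finite symmetric generating set of $\Lambda_{S'}$ then acts with norm at most $1$, as required.

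Otherwise, apply (c). Fix $\ell_0\in S$, points $f,f'\in\prod Z_\ell$ with the same $\ell_0$-coordinate, and $h\in\SL_2(\QQ_{\ell_0})$. Then $f,f',hf',hf$ is a Euclidean rectangle. Integrate over $G_S/\Lambda_S$ the CAT(0) inequality
\[
d(x,z)^2+d(y,w)^2\leq d(x,w)^2+d(y,z)^2+2\,d(x,y)\,d(z,w),
\]
applied to the values of these four maps. For $F(g)=d(f(g),f'(g))$ this gives $\int(F-hF)^2\leq0$. So $F$ is invariant under $\SL_2(\QQ_{\ell_0})$ and $\Lambda_S$, and is constant almost everywhere by density.

Consequently, any countable subset of $\prod_{\ell\neq\ell_0}Z_\ell$ embeds isometrically in $\mathcal B$, by evaluation at almost any point. If $n$ of the $Z_\ell$ were not points, we could choose $\ell_0$ outside these indices and embed an $n$-dimensional box in $\mathcal B$. This is impossible for dimension reasons \cite{Kle}.

Let $S'$ be the set of $\ell$ for which $Z_\ell$ is a point. Any $f\in\prod Z_\ell$ is then a function on $G_{S\setminus S'}$. The image under $f$ of the Haar probability measure of $\prod_{\ell\in S\setminus S'}\SL_2(\ZZ_\ell)$ is $\Lambda_{S'}$-invariant. A ball of mass greater than $1/2$ meets all its translates, so the orbits of $\Lambda_{S'}$ are bounded.
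\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-super}]
The lemma gives $S'$ with $|S'|\geq2$ such that $\Delta=\Lambda_{S'}$ preserves a norm $\nu$. The action of $\Delta$ on the reduction of the unit ball is linear over the residue field of $L$. By (a) its kernel $\Delta'$ has finite index. Every $\gamma\in\Delta'$ satisfies $\|\gamma-1\|_P<1$, and therefore
\begin{equation}\label{eq-prop}
\|\gamma^{p^k}-1\|_P\to0\qquad(k\to\infty).
\end{equation}
In particular, every norm on $P$ is fixed by some $\gamma^{p^k}$.

We claim that $\Lambda'$ fixes $\nu$. The group $\Lambda'$ is dense in the restricted product $G'$ of the $\SL_2(\QQ_\ell)$, $\ell\notin S'\cup\{p\}$, and $\Delta$ is its intersection with a compact open subgroup. So the action on the orbit $\Lambda'\nu$ extends to an action of $G'$ with open stabilizers. The closure of $\Delta'$ is compact open, and by \eqref{eq-prop} it acts on each of its orbits through a $p$-group. Hence, for each $\ell$, an open pro-$\ell$ subgroup of $\SL_2(\QQ_\ell)$ acts trivially on $\Lambda'\nu$. So does its normal closure $\SL_2(\QQ_\ell)$. Thus $G'$ acts trivially, which proves the claim.

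Fix $\varepsilon<1$. Choose $\Lambda''\subset\Lambda'$ open and normal in $\Lambda$, with $\|\lambda-1\|_L\leq\varepsilon$ on $\Lambda''$. The set
\[
\Lambda_\varepsilon=\{\lambda\in\Lambda'':\|\lambda-1\|_P\leq\varepsilon\},
\]
defined using $\nu$, is a normal subgroup of $\Lambda''$. It therefore has finitely many $\Lambda$-conjugates. By \eqref{eq-prop} it contains a power of each element of $\Delta$. So does each conjugate, because $\Lambda$ commensurates $\Delta$. As $\Delta$ has elements of infinite order, the intersection of these conjugates is non-central. It is open by (b).
\end{proof}

\subsection{Uniformization}\label{subsec-unif}
Let $\Omega=\FL\setminus\mathbb P^1(\QQ_p)$. We recall the following facts from \cite{SW} and \cite[\S5]{Pan2}. The height zero Lubin--Tate space at infinite level is a pro-\'etale $\mathcal O_{D_p}^\times$-torsor $\mathcal M\to\Omega$. Let $U_0\subset\Omega$ be an affinoid stable under $K\subset\GL_2(\ZZ_p)$. Then $Y=\mathcal M_{U_0}/K$ is a smooth affinoid curve with a continuous action of $\mathcal O_{D_p}^\times$, in which the scalars belonging to $K$ act trivially. The part of $X_{KK^p}$ over $U_0$ is
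\[
\Lambda^+\backslash\big(Y\times\GL_2(\Af^p)/K^p\big).
\]
A Hecke sheaf of level $K$ on $U_0$ is therefore a finite projective $\OO(Y)$-module $P$ with a semilinear action of $\Lambda^+$.

\begin{prop}\label{prop-J}
The action of $\Lambda$ on $P$ extends to a continuous action of $J$.
\end{prop}

\begin{proof}
Since $\OO(Y)$ is reduced and topologically of finite type, $\|j-1\|\to0$ on $\OO(Y)$ for the spectral norm as $j\to1$ in $J$.

Let $\eta$ be a Shilov point of $Y$. Choose $b$ with $|b(\eta)|=1$ and $|b|<1$ at the other Shilov points. If $a(\eta)\ne0$, the spectral norm of $ab^k$ is $|a(\eta)|$ for large $k$. Applying the estimate to $b$ and $ab^k$ gives $|(ja-a)(\eta)|\leq\|j-1\|\,|a(\eta)|$ whenever $\|j-1\|<1$. So an open subgroup fixes $\eta$, and the completed residue field $L_\eta$ satisfies the hypothesis of Theorem \ref{thm-super}.

As $P$ is a closed subspace of $\prod_\eta P\otimes L_\eta$, we get $\|\lambda-1\|_P\to0$ as $\lambda\to1$. The action extends to $J$ by density.
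\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-fibre} for $x\in\Omega(C')$]
Shrinking $K$, choose $U_0\subset U$ containing $x$. The choice of a point over $x$ identifies $X(N)_x$ with the profinite set $\Lambda\backslash(J\times H/H(N))$, and gives a point $y\in Y(C')$. For $v$ in the fibre of $P$ at $y$, the formula $(j,h)\mapsto jv$ defines an $H$-invariant section. A basis of that fibre gives the required basis.
\end{proof}

\section{Ordinary fibres}\label{sec-ord}

\subsection{Reductions}
It remains to treat $x\in\mathbb P^1(\QQ_p)$, and we may take $C'=C$. The action of $\SL_2(\QQ_p)$ commutes with $H$, so we may assume that $x=\infty$. Let $z$ be the standard coordinate vanishing at $\infty$, and put
\[
K=\left\{\mat abcd\in\GL_2(\ZZ_p):c\equiv0\bmod p^{m+1},\ d\equiv1\bmod p^m\right\}.
\]
Translate by a diagonal matrix, shrink $U$, and take $m\geq2$ large. We may then assume that $U=\{|z|\leq r\}$, with $|p^m|<r<1$ and $r\in p^{\QQ}\setminus p^{\ZZ}$, and that $\EE$ has level $\{k\in K:\det k\equiv1\bmod p^m\}$. Inducing from this subgroup of finite index, we may assume that the level is $K$. Indeed, the original sheaf is an $H$-equivariant direct summand of the induced one, and $H$-invariant functions on the fibre are constant (Lemma \ref{lem-gap}, whose proof is independent of this section).

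Let $Ig(N)$ be the connected component through $c$ of the ordinary locus of $X(K^1,N)$. It is the Igusa cover of level $p^m$, and its preimage at level $N'$ is $Ig(N')$ \cite[Ch.~12--13]{KM}. Let $W$ be the connected component of $U(K^1,N)$ containing $Ig(N)$. Every component of its preimage at level $N'$ surjects onto $W$, and so meets $Ig(N')$. These preimages are therefore connected, and they form a $G_K$-stable tower. We replace $\EE$ by its restriction to this tower, extended by zero.

Let $\partial W$ be the part of $W$ over $U_0=\{|z|=r\}\subset\Omega$. Points over $\{|z|<r\}$ are interior points of the Berkovich space of $W$, so $\partial W$ contains the Shilov boundary. For $j\in\ZZ$ put $\EE_j=\EE\otimes\Omega^1_X(\log)^{\otimes j}$. Restriction is then a closed embedding of Banach spaces
\begin{equation}\label{eq-max}
M_j:=\HH^0(W,\EE_j)\hookrightarrow M_j^\partial:=\HH^0(\partial W,\EE_j).
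\end{equation}

\subsection{$q$-expansions}
Let $V$ be the fibre of $\EE$ at $c$, and let $\rho(a)$ be the action of $\delta(a)$ on $V$, for $a\in Q$. Let $\EE_{c,N'}$ be the formal completion of $\EE$ at $c$ at level $N'$, and $\EE_c=\bigcup_{N'}\EE_{c,N'}$.

\begin{lem}\label{lem-mahler}
We have $\EE_c=V\otimes\bigcup_{N'}C[[q^{1/N'}]]$, equivariantly for $\delta(Q)$, where $V$ is identified with the space of $n(\Af^p)$-invariants.
\end{lem}

\begin{proof}
Take a prime $\ell\nmid Np$ and put $\gamma=\delta(1/\ell)$. This element preserves $\EE_{c,N}$, which is the module of $n(N\hat\ZZ^p)$-invariants, and sends $q$ to $q^\ell$. For $v\in V$, let $v_k\in\EE_{c,N}$ lift $\gamma^{-k}v$. Then $s(v)=\lim\gamma^kv_k$ exists $q$-adically, and $s$ is the unique $\gamma$-equivariant linear section $V\to\EE_c$. By uniqueness, $s$ commutes with $\delta(Q)$. So $s(V)$ is fixed by all $\delta(Q)$-conjugates of $n(N\hat\ZZ^p)$, and these cover $n(\Af^p)$. Finally, no $q^r$ with $r\neq0$ is invariant.
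\end{proof}

Since $W$ is connected, it follows that the algebra $\mathrm{End}(\EE)$ of $G_K$-equivariant endomorphisms embeds in $\mathrm{End}(V)$.

Write $f=\sum a_n(f)q^{n/N}$ for $f\in M_0$, with $a_n(f)\in V$. For $d$ prime to $Np$, let $\sigma_d\in\SL_2(\hat\ZZ)$ be diagonal and congruent to $\mathrm{diag}(d,d^{-1})$ modulo $Np^m$. For $n$ prime to $Np$, the Hecke operators are
\[
S_d=d\sigma_d,\qquad T_n=\sum_{ad=n}\ \sum_{b\in N\ZZ/aN\ZZ}n(b/d)\,\delta(a/d)\,S_d .
\]
They are the usual adelic operators on $X(K^1,N)=X_{KK^p}$, where $K^p\subset\GL_2(\hat\ZZ^p)$ is the group of matrices congruent to $\mat *001$ modulo $N$. Summing over $b$ gives
\begin{equation}\label{eq-qexp}
a_1(T_nf)=n\rho(n)a_n(f),\qquad a_0(T_\ell f)=\ell\rho(\ell)a_0(f)+\rho(\ell)^{-1}a_0(S_\ell f).
\end{equation}

Let $V'$ be the sum of the fibres of $\EE$ at the finitely many cusps $c\sigma_d$ of $W$. The operators $S_d$ identify each summand with $V$. The identification is unique up to the action of a scalar matrix, because $c\sigma_d=c$ only for $d\equiv\pm1\bmod Np^m$. So $\rho$ extends to $V'$, where it commutes with the $S_d$. Put $\alpha_\ell=\ell\rho(\ell)$ and $\beta_\ell=\rho(\ell)^{-1}S_\ell$.

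Trivializing $\Omega_X^1(\log)$ at the cusps by the residue gives surjections $M_j\to V'$. Apply \eqref{eq-qexp} to $\EE_j$. The kernel $M_j^0$ is Hecke-stable, and on $M_j/M_j^0=V'$ we have
\begin{equation}\label{eq-eis}
T_\ell=\ell^{-j}\alpha_\ell+\ell^j\beta_\ell,\qquad \ell S_\ell=\alpha_\ell\beta_\ell .
\end{equation}

\subsection{The $p$-adic Hecke algebra}
Fix $k\geq2$, to be enlarged later. Let $\TT_r$ be the $\ZZ_p$-algebra generated by the $T_\ell$ and $S_\ell=\langle\ell\rangle$, for $\ell\nmid Np$, on modular forms of weight $2$ and level $\Gamma_1(N^kp^r)$. Put $\TT=\lim_r\TT_r$.

Let $\GG$ be the Galois group of the maximal extension of $\QQ$ unramified outside $Np\infty$, and $\kappa$ the $p$-adic cyclotomic character. By Eichler--Shimura theory there are continuous maps $t,d:\GG\to\TT$, with $d$ a character, such that $t(\mathrm{Frob}_\ell)=T_\ell$, $d(\mathrm{Frob}_\ell)=\ell S_\ell$ and
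\begin{equation}\label{eq-pseudo}
t(\sigma)t(\sigma')=t(\sigma\sigma')+d(\sigma')t(\sigma\sigma'^{-1}).
\end{equation}

Let $\VV(N')$ be Katz's ring of $p$-adic modular functions over $C$. It is the completed ring of functions on the Igusa tower over $Ig(N')$, a tower with group $1+p^m\ZZ_p$ that is pro-\'etale on formal models. Its $q$-expansion map is isometric for the supremum norm, and the image contains the expansions of the classical forms of level $\Gamma_1(p^r)\cap\Gamma(N')$ \cite{Kat}. Put $\VV=\bigcup_{N'}\VV(N')$. The next lemma is a form of the classical duality between modular forms and Hecke algebras.

\begin{lem}\label{lem-dual}
Let $\lambda:\TT\to C$ be continuous and $\ZZ_p$-linear. Let $\chi$ be a matrix coefficient of a continuous finite-dimensional $C$-representation of $\prod_{\ell\mid Np}\ZZ_\ell^\times$. Then
\[
\sum_{(n,Np)=1}\chi(n)\lambda(T_n)q^{n/N}\in\VV .
\]
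\end{lem}

\begin{proof}
We may assume that $\lambda$ is integral. Modulo any power of $p$ it factors through some $\TT_r$, and it then lifts to the free module $\TT_r$. Since $\TT_r\otimes C$ is reduced, the lift is a linear combination of systems of eigenvalues. Likewise, $\chi$ is a uniform limit of combinations of Dirichlet characters of bounded tame conductor. So the series is a uniform limit of classical forms of bounded tame level.
\end{proof}

Let $\GG^\circ$ be the dense open subset of $\GG$ where $\kappa$ is not a root of unity. It contains all Frobenius elements.

\begin{lem}\label{lem-generic}
Let $\chi$ be a continuous map from $\GG^\circ$ to an abelian topological group, such that $\chi(\sigma\sigma')=\chi(\sigma)\chi(\sigma')$ whenever all three terms are defined. Then $\chi$ extends to a continuous homomorphism on $\GG$.
\end{lem}

\begin{proof}
Put $\tilde\chi(g)=\chi(g\sigma)/\chi(\sigma)$, for $\sigma\in\GG^\circ\cap g^{-1}\GG^\circ$. Two choices $\sigma,\sigma'$ give the same value when $\sigma^{-1}\sigma'\in\GG^\circ$, and hence always, by comparison with a third. Then $\tilde\chi$ is a homomorphism extending $\chi$, and it is continuous on a non-empty open set.
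\end{proof}

\subsection{Continuity of the Hecke action}
To \emph{twist} $\EE$ by a homomorphism $\theta:Q\to\mathrm{End}(\EE)^\times$ is to multiply the action of $g$ by $\theta(\det g)$. This does not change the action of $H$, so it is harmless for Theorem \ref{thm-fibre}.

\begin{prop}\label{prop-T}
After twisting $\EE$ and enlarging $k$, the Hecke operators on every $M_j$ come from a continuous action of $\TT$.
\end{prop}

\begin{proof}
\emph{Step 1: the defect of continuity.} Let $P$ be the module attached to $\EE|_{U_0}$ in \S\ref{subsec-unif}. For $a\in Q'=Q\cap(1+p^m\ZZ_p)^2$, choose $\lambda\in\Lambda^+$ of reduced norm $a$ and put
\[
\tau(a)=\lambda\circ(\lambda/\sqrt a)^{-1}\in\mathrm{Aut}_{\OO(Y)}(P).
\]
Here $\lambda/\sqrt a\in J$ acts by Proposition \ref{prop-J}. This does not depend on $\lambda$. By density, $\Lambda^+$ normalizes the action of $J$ through conjugation in $D_p^\times$. It follows that $\tau(a)$ commutes with $\Lambda^+$ and that $\tau$ is a homomorphism.

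Taking $\lambda=a$ shows that $\tau(a)^2=\tau(a^2)$ is the restriction of the action $z(a)\in\mathrm{End}(\EE)$ of the scalar matrix $a$. The $z(a)$ generate a finite-dimensional commutative algebra, whose unit group is divisible, and $Q'$ is free abelian. So there is a homomorphism $\tau_0$ from $Q$ to this unit group with $\tau_0^2=z$ on $Q'$. After twisting by $\tau_0^{-1}$ we have $\tau^2=1$.

Now $\tau(Q')$ is finite and generates an algebra $R\simeq C^h$ of endomorphisms of $\EE|_{U_0}$. Extend $\tau$ to a homomorphism $Q\to R^\times$; its image is still finite.

\emph{Step 2: the action on $M_j^\partial$.} The action $\lambda\mapsto\tau(\Nrd\,\lambda)^{-1}\lambda$ of $\Lambda^+$ on $P$ is given near $1$ by $\lambda/\sqrt{\Nrd\,\lambda}\in J$. So it extends continuously to $\mathcal O_{D_p}^\times$. An element of $M_0^\partial$ is a $\Lambda^+$-equivariant map $f:\GL_2(\Af^p)/K^p\to P$. Sending $f$ to $(u,g)\mapsto u^{-1}\tau(\det g)^{-1}f(g)$, where $\det g$ is read in $\Af^{p,\times}/\hat\ZZ^{p,\times}=Q$, gives a closed embedding
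\[
M_0^\partial\hookrightarrow\mathcal C^0\big(\Lambda^+\backslash(\mathcal O_{D_p}^\times\times\GL_2(\Af^p)/K^p),\,P\big).
\]
By the Jacquet--Langlands correspondence and the density of locally constant functions, $\TT$ acts continuously on the target. (Characters of the norm correspond to Eisenstein series.) The same applies to $\EE_j$, with the same $\tau$. We obtain a continuous action of $\TT$ on $M_j^\partial$, commuting with $R$, in terms of which the actual Hecke operators are
\begin{equation}\label{eq-twist}
T_\ell=\tau(\ell)\,t(\mathrm{Frob}_\ell),\qquad \ell S_\ell=\tau(\ell)^2\,d(\mathrm{Frob}_\ell).
\end{equation}

\emph{Step 3: elements of $R$ that extend to $W$.} Let $R_1\subset R$ be the subalgebra of restrictions of elements of $\mathrm{End}(\EE)$. Let $\mathcal Z\subset\GG\times\tau(Q)$ be the closure of the set of all pairs $(\mathrm{Frob}_\ell,\tau(\ell))$. It surjects onto $\GG$ by Chebotarev's theorem. We claim that
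\begin{equation}\label{eq-claim}
(\sigma,s),\ (\sigma',s'),\ (\sigma\sigma',s'')\in\mathcal Z,\quad \sigma,\sigma',\sigma\sigma'\in\GG^\circ\quad\Longrightarrow\quad ss's''^{-1}\in R_1 .
\end{equation}

Let $\mathfrak A_j$ be the algebra of bounded operators on $M_j^\partial$ that preserve $M_j$ and $M_j^0$. By \eqref{eq-max} it is closed under pointwise limits. By \eqref{eq-twist}, it contains $s\,t(\sigma)$ and $s^{-1}t(\sigma)/d(\sigma)$ for all $(\sigma,s)\in\mathcal Z$. Hence it contains $e(\sigma)=t(\sigma)^2/d(\sigma)$ for all $\sigma$, and it contains $ss's''^{-1}u$, where
\[
u=t(\sigma)t(\sigma')t(\sigma\sigma')/d(\sigma\sigma').
\]
Using \eqref{eq-pseudo} one finds
\[
2u=e(\sigma)e(\sigma')+e(\sigma\sigma')-e(\sigma\sigma'^{-1}),\qquad u^2=e(\sigma)e(\sigma')e(\sigma\sigma').
\]
In particular $u\in\mathfrak A_j$.

We show that $u$ is invertible on $V'=M_j/M_j^0$ for all but finitely many $j$. Triangularize the $\alpha_\ell$ and $\beta_\ell$ simultaneously, and let $x_\ell$ be a given diagonal entry of $\alpha_\ell/\beta_\ell$. By \eqref{eq-eis}, the corresponding entry of $e(\mathrm{Frob}_\ell)$ is $\ell^{-2j}x_\ell+2+\ell^{2j}x_\ell^{-1}$. Let $\mathrm{Frob}_\ell$ tend to $\sigma\in\GG^\circ$. Convergence for $j=0$ and $j=1$ forces $x_\ell$ to tend to some $x\in C^\times$. The entry of $e(\sigma)$ vanishes only if $\kappa(\sigma)^{2j}=-x$, hence for at most one $j$. The formula for $u^2$ now gives the assertion.

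For such a $j$, choose $f_1,\dots,f_n\in uM_j$ forming a basis of $\EE_j$ at $c$. The sections $ss's''^{-1}f_i$ lie in $M_j$. So $ss's''^{-1}$ is the restriction of a meromorphic endomorphism of $\EE$ on $W$. This endomorphism is $G_K$-invariant by analytic continuation, and it has no poles by Lemma \ref{lem-free}. This proves \eqref{eq-claim}.

\emph{Step 4: conclusion.} By \eqref{eq-claim}, $\mathcal Z$ induces over $\GG^\circ$ the graph of a multiplicative map to $R^\times/R_1^\times$. This map has finite image and closed graph, so it is locally constant. By Lemma \ref{lem-generic} and the Kronecker--Weber theorem, $\ell\mapsto\tau(\ell)\bmod R_1^\times$ is a Dirichlet character unramified outside $Np$.

As $R_1^\times$ is divisible, it has a complement in $R^\times$. Write $\tau=\tau_1\tau_2$ accordingly, and twist $\EE$ by $\tau_1^{-1}$. Then \eqref{eq-twist} holds with $\tau_2$ in place of $\tau$, and the $h$ components of $\ell\mapsto\tau_2(\ell)$ are Dirichlet characters. Twisting by such characters preserves forms of weight $2$ and raises the tame level by a bounded amount. So, for larger $k$, the actual Hecke operators define a continuous action of $\TT$ on $M_j^\partial$. It preserves the closed subspace $M_j$.
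\end{proof}

From now on $\EE$ is twisted in this way.

\begin{coro}\label{cor-rho}
The map $n\mapsto n\rho(n)$, for $n$ prime to $Np$, extends to a continuous representation of $\prod_{\ell\mid Np}\ZZ_\ell^\times$.
\end{coro}

\begin{proof}
Let $t_j(\sigma)$ be the action of $t(\sigma)$ on $M_j/M_j^0=V'$. It lies in the commutative algebra generated by the $\alpha_\ell$ and $\beta_\ell$. The action of $d(\sigma)$ does not depend on $j$. The equations
\[
t_j=\kappa^{-j}\alpha+\kappa^j\beta
\]
for $j=0,1$ define continuous functions $\alpha,\beta$ on $\GG^\circ$. By \eqref{eq-eis} and density, $\alpha(\mathrm{Frob}_\ell)=\alpha_\ell$, the equations hold for all $j$, and $\alpha\beta=d$.

Substitute them in \eqref{eq-pseudo}, assuming that $\sigma,\sigma',\sigma\sigma',\sigma\sigma'^{-1}\in\GG^\circ$. Comparing the coefficients of the function $j\mapsto\kappa(\sigma\sigma')^{-j}$ gives $\alpha(\sigma)\alpha(\sigma')=\alpha(\sigma\sigma')$. The condition on $\sigma\sigma'^{-1}$ can be dropped by continuity. We conclude by Lemma \ref{lem-generic} and the Kronecker--Weber theorem.
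\end{proof}

\subsection{End of the proof of Theorem \ref{thm-fibre}}
Let $\mu\in V^\vee$, viewed as a formal section of $\EE^\vee$ at $c$. Let $f\in M_0$ and $y=\mu(f)\in C[[q^{1/N}]]$. Let $\Pi$ be the operator that keeps only the terms $q^{n/N}$ with $(n,Np)=1$. By \eqref{eq-qexp},
\[
\Pi y=\sum_{(n,Np)=1}\mu\big((n\rho(n))^{-1}a_1(T_nf)\big)\,q^{n/N}.
\]
Proposition \ref{prop-T}, Corollary \ref{cor-rho} and Lemma \ref{lem-dual} give $\Pi y\in\VV$. Replacing $f$ by $gf$ gives $\Pi(gy)\in\VV$ for all $g\in\OO(W)$.

The element $n(1/p)\in\SL_2(\QQ)$ normalizes the level. So the substitutions $[\zeta]:q^{1/N}\mapsto\zeta q^{1/N}$, for $\zeta^{pN}=1$, are automorphisms of $A=\OO(Ig(N))$. We have $\Pi=\sum c_\zeta[\zeta]$, with $c_1=\varphi(pN)/pN\neq0$. The homomorphisms $[\zeta]:\OO(W)\to\mathrm{Frac}\,A$ are distinct, hence linearly independent. There are thus $g_i\in\OO(W)$ and $g_i'\in\mathrm{Frac}\,A$ such that $\sum_ig_i'\cdot[\zeta]g_i$ equals $1$ for $\zeta=1$ and $0$ otherwise. Then
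\[
c_1y=\sum_ig_i'\,\Pi(g_iy)\in\VV':=\VV\otimes_A\mathrm{Frac}\,A .
\]

It follows that $\mu$ is the expansion of an element of $\EE^\vee\otimes\VV'$. Its stabilizer in $H$ is open and contains $n(\Af^p)$, so it is all of $H$.

We claim that an $H$-invariant element of $\EE^\vee\otimes\VV'$ lies in $\EE^\vee\otimes\VV$. The Igusa tower splits over each residue disc, so divisibility in $\VV(N')$ by a non-zero element of $A$ can be tested on the formal completions at $C$-points. It therefore suffices to exclude poles at the $C$-points of the Igusa tower of infinite tame level. As in Lemma \ref{lem-free}, poles can only be cusps. There is no pole at $c$, by invariance under $n(\Af^p)$.

The group $(1+p^m\ZZ_p)\times H$ preserves the space of $H$-invariant elements. It also acts transitively on the cusps of the tower. Indeed, $\ZZ_p^\times\times\SL_2(\hat\ZZ^p)$ does, the elements $\mathrm{diag}(a,a^{-1})$ with $a\in Q$ fix $c$, and $Q$ is dense in $\ZZ_p^\times$. This proves the claim.

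We have shown that $V^\vee\subset(\EE^\vee\otimes\VV)^H$. The same argument for the dual sheaf gives $V\subset(\EE\otimes\VV)^H$. Dual bases of $V$ and $V^\vee$ pair to the identity matrix, so $\EE\otimes\VV=V\otimes\VV$. Pull back to $X(N')_\infty$, whose ring of functions contains $\VV(N')$. The resulting invariant basis descends to level $N$ by averaging. \qed

\section{Proof of the theorem}\label{sec-proof}

\subsection{Invariant functions}
Fix a prime $\ell\nmid Np$ and put $h_0=n(1/\ell)\in\SL_2(\QQ_\ell)\subset H$. Norms of functions are supremum norms.

\begin{lem}\label{lem-gap}
Let $x\in\FL(C')$, let $g$ be a function on $X(N)_x$, and let $y$ be a $C'$-point of $X(N)_x$. Then $\|g-g(y)\|\leq\|h_0g-g\|$.
\end{lem}

\begin{proof}
Put $\varepsilon=\|h_0g-g\|$. The $h\in H$ with $\|hg-g\|\leq\varepsilon$ form a subgroup. It contains $h_0$ and $\SL_2(\ZZ_\ell)$, hence $\SL_2(\QQ_\ell)$. If $x\in\Omega(C')$, this group has dense orbits on $\Lambda\backslash(J\times H)$ by strong approximation, and we are done.

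Otherwise we may assume that $x=\infty$. The ring of functions on the fibre is the completed union of those of the ordinary components through $c$ at the levels $\Gamma(p^rN)$ \cite[\S3.3]{Sch15}. These components have smooth irreducible reduction \cite[Ch.~13]{KM}, so the $q$-expansion $g=\sum a_sq^s$ is isometric. For $s\neq0$, some $n(u)$ with $u\in\QQ_\ell$ multiplies $a_s$ by a non-trivial $\ell$-th root of unity. Hence $|a_s|\leq\varepsilon$, and $\|g-a_0\|\leq\varepsilon$.
\end{proof}

\begin{coro}\label{cor-inv}
For every perfectoid $S\to\FL$, we have $\OO(X(N)_S)^H=\OO(S)$. In particular $\Oh^H=\OO_{\FL}$.
\end{coro}

\begin{proof}
By $v$-descent we may assume that $X(N)_S\to S$ has a section $s$. If $g$ is invariant, then $g-s^\star g$ vanishes on every fibre.
\end{proof}

\subsection{Nilpotent Sen operators}
We use the following facts from \cite{Fal,RC1}. A pro-Kummer-\'etale vector bundle $\mathcal F$ on a log smooth curve has a Sen operator $\theta:\mathcal F\to\mathcal F\otimes\Omega^1(\log)$, which is functorial in the bundle and in the curve. Locally for the Kummer-\'etale topology there is a toric tower $R\to R_\infty$, with group $\Gamma=\gamma^{\ZZ_p}$, on which the sections of $\mathcal F$ are $M\otimes_RR_\infty$. Here $M$ is a finite projective $R$-module, on which $\gamma$ acts by the exponential of a component of $\theta$. Tate's normalized traces show that $R_\infty^\Gamma=R$ and $R\cap(\gamma-1)R_\infty=0$.

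Suppose that $\gamma$ acts on $M$ by $\exp\theta$ with $\theta$ nilpotent, and adjoin a variable $y$ with $\gamma y=y+1$. Then, as in \cite{LZ},
\begin{equation}\label{eq-simpson}
(M\otimes_RR_\infty[y])^\Gamma=\exp(-y\theta)M .
\end{equation}
Indeed, the right side is invariant and its base change to $R_\infty[y]$ is the whole module. Moreover $R_\infty[y]^\Gamma=R$, as one sees from the two leading coefficients of an invariant polynomial.

\begin{lem}\label{lem-completed}
Let $\hat\EE$ be a completed Hecke sheaf on $U$. There is $\EE\in\Hec(\Osm|_U)$ such that $\hat\EE\simeq\EE\otimes\Oh$, locally on $U$ and equivariantly for $H$. Hence Theorem \ref{thm-fibre} also holds for $\hat\EE$.
\end{lem}

\begin{proof}
View $\hat\EE$ as a pro-Kummer-\'etale bundle on $U(K^1,N)$. The coefficients of the characteristic polynomial of its Sen operator are sections of $\Omega^1_X(\log)^{\otimes i}\otimes\Oh=\mathcal T_{\FL}^{\otimes i}\otimes\Oh$, invariant under $H\times K^1$. They vanish by Corollary \ref{cor-inv} and \eqref{eq-noinv}. So the Sen operator is nilpotent.

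Let $\mathcal A=\bigcup_k\mathrm{Sym}^k\mathcal A_1$ be the algebra of functions on the affine bundle of splittings of the tautological sequence on $\FL$. By \cite[\S3.5.6]{Pil}, $\mathcal A_1\otimes\Oh$ is the Faltings extension, and its Sen operator is nilpotent and nowhere zero.

Cover $U(K^1,N)$ by small affinoids, and use the double towers $B_{K^1,n}$ of \cite[\S3.5.2]{Pil}, with $K^1$ small and $n$ large. The Sen module of $\mathcal A_1$ has a basis $1,y$ as above. By \eqref{eq-simpson}, the invariants of $\hat\EE\otimes\mathcal A$ over $B_{K^1,n}$ form a finite projective module whose base change is $\hat\EE\otimes\mathcal A$. After shrinking $K^1$, the Galois extension $B_{K^1}\to B_{K^1,n}$ is \'etale by Abhyankar's lemma, so this module descends to $B_{K^1}$.

Thus $\EE=(\hat\EE\otimes\mathcal A)^{K^1}$ is a vector bundle on $U(K^1,N)$, and $\EE\otimes\Oh\otimes\mathcal A=\hat\EE\otimes\mathcal A$. This identity shows that the formation of $\EE$ commutes with raising $N$, so $\EE$ is a Hecke sheaf. Specializing the identity along a local section $\mathcal A\to\OO_{\FL}$ proves the lemma.
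\end{proof}

\subsection{Descent along $\pi_{HT}$}

\begin{prop}\label{prop-descent}
Let $\EE$ be a completed Hecke sheaf on $U$. Then $S\mapsto\EE(X(N)_S)^H$ is a $v$-vector bundle $\EE^\natural$ on $U$, independent of $N$, and $\pi_{HT}^\star\EE^\natural=\EE$.
\end{prop}

\begin{proof}
Let $S$ be a strictly totally disconnected perfectoid space \cite{Sch17} over a standard affinoid of $U$, and let $s$ be a section of $X(N)_S\to S$. Such spaces cover $U$ for the $v$-topology. By Corollary \ref{cor-inv}, it suffices to find an invariant basis of $\EE$ on the affinoid perfectoid space $X(N)_S$.

We may assume that $s^\star\EE$ has a basis $b$. Let $t$ be a connected component of $S$. By Theorem \ref{thm-fibre} and Lemmas \ref{lem-gap} and \ref{lem-completed}, $\EE$ has a unique invariant basis $e_t$ on $X(N)_t$ with $s^\star e_t=b$.

Fix $\varepsilon<1$. The ring of functions on $X(N)_t$ is the completed colimit of those over the open and closed neighbourhoods of $t$. We can therefore approximate $e_t$ by a basis $e$ over such a neighbourhood, and normalize it so that $s^\star e=b$. If the approximation is close enough and the neighbourhood small enough, then $h_0e=e\,a$ with $\|a-1\|\leq\varepsilon$. A finite partition of $S$ gives a basis $e^\varepsilon$ on all of $X(N)_S$ with both properties.

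On any fibre, write $e^\varepsilon=e_tg$. Then $h_0g=ga$ and $s^\star g=1$. Lemma \ref{lem-gap} gives $\|g-1\|\leq\varepsilon\|g\|$, and hence $\|g-1\|\leq\varepsilon$. This bound is uniform in $t$. So the $e^\varepsilon$ converge, as $\varepsilon\to0$, to a basis that restricts to $e_t$ on every fibre. This basis is invariant.
\end{proof}

The functor $\natural$ is exact and commutes with tensor products, since both properties can be checked on the $v$-cover $X(N)$. Let $\nu:\FL_v\to\FL_{\text{\'et}}$ be the projection, so that $\mathrm R^1\nu_\star\OO=\Omega^1_{\FL}$ \cite{Sch13}. By \eqref{eq-B1}, $\BB_1^\natural$ is an extension of $\nu^\star\Omega^1_{\FL}$ by $\OO$. Its connecting map $\Omega^1_{\FL}\to\mathrm R^1\nu_\star\OO$ is multiplication by a global function on $\FL$, that is, by a constant.

\begin{lem}\label{lem-nonzero}
This constant is not zero.
\end{lem}

\begin{proof}
Otherwise $\nu_\star\BB_1^\natural$ is an extension of $\Omega^1_{\FL}$ by $\OO_{\FL}$, and it splits because $\HH^1(\FL,\mathcal T_{\FL})=0$. The splittings form an affine space under $\HH^0(\FL,\mathcal T_{\FL})=\mathfrak{sl}_2$, with a continuous action of $\SL_2(\ZZ_p)$. Since $\HH^1(\SL_2(\ZZ_p),\mathfrak{sl}_2)=0$, there is a fixed point. It is an $H$-invariant section of $\mathcal P$ on $X(\SL_2(\ZZ_p),N)$, and it is algebraic by GAGA.

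Over $\mathbb C$, this gives a holomorphic map $f$ from the upper half plane to $\mathbb P^1(\mathbb C)$, with $f(w)\neq w$ for all $w$. It commutes with $\SL_2(\ZZ_{(p)})$, hence with $\SL_2(\mathbb R)$. The stabilizer of $w$ fixes only $w$ and $\bar w$. So $f(w)=\bar w$, which is not holomorphic.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm-main}}
(1) We may assume that $\EE$ is completed. The bundle $\EE^\natural$ is $K^1$-equivariant, so its Sen operator is nilpotent by \eqref{eq-noinv}. By Lemma \ref{lem-nonzero}, the sections of $\BB^\natural=\bigcup_k\BB_k^\natural$ on a toric tower are $R_\infty[y]$, with $\gamma y=y+1$. By \eqref{eq-simpson} and \'etale descent, we get $\BB^H=\OO_{\FL}$, the sheaf
\[
\FF:=\DD(\EE)=\nu_\star(\EE^\natural\otimes\BB^\natural)
\]
is a vector bundle, and $\FF\otimes\BB^\natural=\EE^\natural\otimes\BB^\natural$. Pulling back along $\pi_{HT}$ gives
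\begin{equation}\label{eq-comp}
\FF\otimes\BB=\EE\otimes\BB .
\end{equation}

The derivation $\partial$ commutes with $H$, so it induces a Higgs field $\phi$ on $\FF$. The group $G_K/H=K^1\times Q'$ acts on $(\FF,\phi)$, and its second factor gives $\tau$.

It remains to differentiate the action of $K^1$. For $V$ standard, $\FF(V)$ is a closed submodule of the Banach module of level $N$ sections of $\EE\otimes\BB_k$ over $V$, for large $k$. So a small $K^1$ acts continuously on the finite $\OO(V)$-module $\FF(V)$. An open subgroup then acts trivially modulo $p^2$ on a lattice, and the action is locally analytic \cite[\S2.1]{RC1}. Its derivative is the $\mathfrak{sl}_2$-action.

(2) Under \eqref{eq-comp}, the operator $\phi+\partial$ corresponds to $1\otimes\partial$. Taking kernels gives $\VBh(\DD(\EE))=\EE$. Conversely, Lemma \ref{lem-VB} gives $\DD(\VBh(\FF))=\FF\otimes\BB^H=\FF$, compatibly with $\phi$ and with $G_K$.

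(3) The functor $\EE\mapsto\EE\otimes\Oh$ is fully faithful on $\Hec(\Osm|_U)$, because $(\EE\otimes\Oh)^{sm}=\EE$. By Lemma \ref{lem-VB}, its image contains $\VBh(\Hig(U)^{\nn})$. Conversely, let $\FF=\DD(\EE)$. Locally $\FF\otimes\Oh\simeq\EE\otimes\Oh$, equivariantly for a small $K^1$, so $(\FF\otimes\Oh)^{sm}$ has the same rank as $\FF$. By Theorem \ref{thm-pil}, this is also the rank of the subbundle $\HH^0(\nn,\FF)$. Hence $\nn$ kills $\FF$. \qed

\subsection{Consequences and examples}\label{subsec-ex}
\begin{proof}[Proof of Corollary \ref{cor-main}]
The conditions that $\phi=0$ and that $\tau$ be continuous define a full subcategory that is stable under subquotients. The formula for $\FF$ follows from Theorem \ref{thm-pil} and Corollary \ref{cor-inv}. For the last assertion, filter an object of $\Hig(U)^{\nn}$ by the kernels of the powers of $\phi$. On each graded piece, $\tau$ generates a finite-dimensional commutative algebra. We can therefore refine the filtration so that $\tau$ acts on the new graded pieces by characters, and these extend to $Q$.
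\end{proof}

In rank one, $\phi=0$ by nilpotence. By \cite[\S2.3.3]{Pil}, every invertible equivariant sheaf near $\infty$ is some $\OO_\infty^\kappa$. Its image under $VB$ is the sheaf of overconvergent forms of weight $\kappa$ \cite[\S3.4.3]{Pil}. This proves Example \ref{ex1}.

On $\FL$, the sections of the twists of an $\mathfrak{sl}_2$-equivariant sheaf have finite dimension, so the action integrates to $\SL_2$. If $\nn$ acts trivially, the sheaf is $\bigoplus_k\OO(k)\otimes V_k$, and a Higgs field is a collection of linear maps $V_k\to V_{k+2}$. This is the same as an algebraic representation of the Borel subgroup, which proves Example \ref{ex2}. For instance, $\mathcal N_1$, which is a twist of $\HH_1^{dR}(E)$, corresponds to $\OO\oplus\Omega^1_{\FL}$ with its tautological Higgs field.

\end{document}
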